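# Convergence in law of the maximal displacement of a branching diffusion in space-time inhomogeneous environment

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study a branching diffusion in $\mathbb R^d$, run for a time $n$, whose diffusion matrix, drift and branching rate vary on the scale $n$ in both time and space. When the optimal path is unique and non-degenerate, we prove that the maximal displacement, centred by $v^*n+l^*n^{1/3}+c^*\log n$, converges in law. The three constants are explicit. The optimal path may join and leave the boundary of the population any finite number of times, and $c^*$ is a sum over these junctions. The same proof gives convergence to a travelling wave for the Fisher–KPP equation in a slowly varying medium, with the front located up to $o(1)$.

## 1 Introduction

A *branching diffusion* starts from one particle at the origin of $\mathbb R^d$. Particles move as independent diffusions and split in two at random times. We run the process for a time $n$, let its coefficients vary on the scale $n$, and study its maximal displacement $M_n$.

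For constant coefficients on the line, Bramson [6] proved that $M_n$ converges in law after subtraction of a linear and a logarithmic term. Lalley and Sellke [17] identified the limit as a randomly shifted Gumbel law.

When the coefficients depend on time only, Fang and Zeitouni [11] found that a decreasing variance creates a delay of order $n^{1/3}$. Its coefficient was computed by Nolen, Roquejoffre and Ryzhik [21]. Maillard and Zeitouni [19] added the logarithmic term and proved convergence in law with a centring known up to $O(1)$. Mallein [20] obtained the $n^{1/3}$ term for branching random walks without any monotonicity assumption. His optimal path runs partly along the boundary of the population and partly inside it. Bovier and Hartung [4] treated the case in which it stays inside.

When the coefficients also depend on space, the first order is given by the geometric optics of Freidlin [13] and of Evans and Souganidis [10]. Related first-order results for particle systems are in [2, 8, 18]. Berestycki, Geldbach and Pain [3] proved tightness in a planar model whose polynomial delay has a different origin.

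In this article we prove the analogue of Bramson's theorem for space-time dependent coefficients in any dimension, again without monotonicity. We assume that the optimal path is *regular*, a non-degeneracy condition stated in Section 1.2. Section 5 gives examples. We do not prove that the condition is generic, and we make no claim when it fails.

The proof follows the solution of the F-KPP equation along the optimal path, one arc at a time. On the boundary of the population we glue a travelling wave to a solution of a linear Dirichlet problem, an idea that comes from [7, 15, 21]. The Airy function enters as in [19, 20, 21], and the geometry is that of Keller's creeping rays [16]. The main step is to show that the *ratio* of the true and approximate solutions tends to 1 over a time of order $n$. The nonlinearity has the right sign for this, and the remaining error is integrable along a Doob transform that behaves like the Ferrari–Spohn diffusion [12].

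**Notation.** The positive constants $c,C$ do not depend on $n$ and may change between occurrences. We take $n$ large and set $L=\log^2n$. A bound holds *near* a point if it holds on a neighbourhood independent of $n$. Functions $F_n$ *converge at* $P$ if $F_n(P_n)$ converges for every sequence $P_n\to P$. They are then bounded near $P$.

### 1.1 Branching diffusion notation

Let $a$ (symmetric matrices), $b$ (vectors) and $r$ be smooth functions on $\mathbb R\times\mathbb R^d$, bounded with all their derivatives, with $a\ge cI$ and $r\ge c$. At time $s\le n$, a particle at $X$ has diffusion matrix $a$, drift $b$ and branching rate $r$, all evaluated at $(1-s/n,X/n)$. Throughout the paper, $t=1-s/n$ is thus the *remaining* time.

For a smooth function $f$, for instance a coordinate, set
$$M_n=\max\, n f(X/n),$$
the maximum being over the positions $X$ of the particles at time $n$.

Write $\Delta_a=\sum a_{ij}\partial_{ij}$ and $|p|_a^2=p\cdot ap$. Let $u(t,x)$ be the probability that a particle at $nx$, with remaining time $nt$, has a descendant in a given target set at time $n$. By McKean's representation,
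$$\partial_tu=\frac1{2n}\Delta_au+b\cdot\nabla u+nr\,u(1-u).\tag{1.1}$$

### 1.2 The optimization problem

Set
$$\kappa(t,x,p)=\tfrac12|p|_a^2-b\cdot p+r,\qquad g(t,x,p)=\tfrac12|p|_a^2-r,$$
and let $\kappa^*$ be the Legendre transform of $\kappa$ in $p$. An absolutely continuous path $\gamma$ with $\gamma_1=0$ is *admissible* if
$$e_t:=-\int_t^1\kappa^*(s,\gamma_s,\dot\gamma_s)\,ds\ge0\quad\text{for all }t\in[0,1].$$
Heuristically, $\exp(ne_t)$ particles follow $\gamma$ until the remaining time is $t$. Let $v^*$ be the maximum of $f(\gamma_0)$ over admissible paths. A maximiser is an *optimal path*.

A *free ray* is a solution of $\dot x=\partial_p\kappa$, $\dot p=-\partial_x\kappa$. On $\{g=0\}$, define $\mu$ so that $2r\mu$ is the derivative of $g$ along free rays:
$$\mu=\frac{\partial_tg+\partial_xg\cdot\partial_p\kappa-\partial_pg\cdot\partial_x\kappa}{2r}.$$
A *gliding ray* is a solution, in $\{g=0\}$, of $\dot x=\partial_p\kappa$, $\dot p=-\partial_x\kappa-\mu p$. Gliding rays are the normalised characteristics of the Huygens Hamiltonian $\sqrt{2r}\,|p|_a-b\cdot p$. Along rays of both kinds, $\kappa^*=g$.

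**Definition 1.1.** An optimal path $\gamma$ is *regular* if it satisfies the following three conditions.

**(R1)** It is the only optimal path.

**(R2)** There are times $0=t_0<\dots<t_m=1$ at which $e$ vanishes, and a continuous $p$ with $p_0=-\theta_0\nabla f(\gamma_0)\ne0$ and $\theta_0>0$. On the *arcs* $[t_i,t_{i+1}]$, the pair $(\gamma,p)$ is alternately of two kinds:

- a gliding ray, with $\mu>0$ on the closed arc;
- a free ray, with $e>0$ on the open arc.

If the first arc is free, then $g>0$ at $t=0$. If the last arc is free, then $g<0$ at $t=1$.

**(R3)** There is no focal point. Precisely, let $\Gamma_0=\{f=v^*\}$ and embed each arc, by induction, in a family of neighbouring rays.

- *Free arc.* For the first arc, take the free rays that leave $\Gamma_0$ at time 0 with normal momentum. Otherwise take those that start from a point $(t,x,p)$ of the previous family. There are $d$ parameters. We require the position at time $t$ to be a local diffeomorphism of the parameters, for each $t\in(t_i,t_{i+1}]$. Let $J(t,x)$ be the integral of $g$ along the ray that reaches $(t,x)$.
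- *Gliding arc.* For the first arc, take the gliding rays that leave $\Gamma_0$ at time 0 with normal momentum. Otherwise take those that start from a point of the previous family where $J=g=0$. There are $d-1$ parameters. We require the position at time $t$ to be an immersion, for each $t\in[t_i,t_{i+1}]$.

At the end of a free arc followed by a gliding arc, we have $\nabla J\neq0$, while $\dot J=0$ and $\dot g=2r\mu>0$ along the free ray. So $\{J=g=0\}$ is indeed a manifold of dimension $d-1$, to which the rays are not tangent.

The rays of a gliding family, slightly prolonged at both ends, sweep a hypersurface $\Gamma$ of space-time. Let $\psi(t,\cdot)$ be the signed distance to the section $\Gamma_t$ in the metric $2ra^{-1}$, increasing in the direction of $p$. By the method of characteristics, $\nabla J=p$ and $\nabla\psi=p$ on the rays of the respective families, and
$$\partial_tJ+\kappa(t,x,\nabla J)=0,\qquad|\nabla\psi|_a^2=2r,\qquad\partial_t\psi+\kappa(t,x,\nabla\psi)=-\mu\psi.\tag{1.2}$$
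The last equation extends $\mu$ smoothly off $\Gamma$. On $\Gamma$ we set $\beta=\mu/r$.

### 1.3 Asymptotic of the maximal displacement

Let $\mathcal G$ be the union of the gliding arcs and let $\alpha_1\approx-2.338$ be the largest zero of $\mathrm{Ai}$. With all coefficients evaluated along $\gamma$, set
$$\theta_t=\theta_0\exp\Big(-\int_{\mathcal G\cap[0,t]}\mu\,ds\Big),\qquad l^*=\alpha_1\int_{\mathcal G}\frac{(r\mu^2)^{1/3}}{\theta_t}\,dt,\qquad c^*=\sum_{i=0}^{m-1}\frac{\nu_i}{\theta_{t_i}},$$
where $\nu_i$ is given by the following table.

| The arc $[t_i,t_{i+1}]$ is | $i=0$ | $i\ge1$ |
|---|---|---|
| gliding | $-1$ | $-1/3$ |
| free | $-1/2$ | $+1/6$ |

Let $q=|p_1|_a^2/(2r)$, evaluated at $(1,0)$. Thus $q=1$ if the last arc is gliding, and $0\le q<1$ otherwise. Let $U_q$ be the travelling wave
$$qU_q''+(1+q)U_q'+U_q(1-U_q)=0,\qquad U_q(-\infty)=1,\quad U_q(+\infty)=0,$$
normalised as in Section 1.4.

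**Theorem 1.2 (Convergence in law).** *Assume that the optimal path is regular. There exists $y^*\in\mathbb R$ such that, for all $y\in\mathbb R$,*
$$\lim_{n\to\infty}\mathbf P\big(M_n\ge v^*n+l^*n^{1/3}+c^*\log n+y\big)=U_q\big(\theta_1(y-y^*)\big).$$
*If $\gamma$ consists of one gliding arc then, with the universal constants $c_0,C_B$ of Section 1.4,*
$$y^*=\frac1{\theta_0}\log\frac{2\sqrt\pi\,C_B\,\beta(0,\gamma_0)}{c_0}+\int_0^1\Big(\frac{\dot\beta}\beta-\mu-\Delta_a\psi\Big)\frac{dt}{2\theta_t}.\tag{1.3}$$

**Theorem 1.3 (The F-KPP front).** *Under the same assumption, let $u$ solve (1.1) with $u(0,\cdot)=\mathbf 1_{\{f\ge v^*\}}$. If $x_n=O(n^{-2/3})$ and*
$$n\,p_1\cdot x_n-\theta_1\big(l^*n^{1/3}+c^*\log n+y^*\big)\to z\in\mathbb R,$$
*then $u(1,x_n)\to U_q(z)$.*

For coefficients that depend on time only, $l^*$ is the constant of [20]. A single gliding arc gives the centring of [19], and a single free arc gives that of [4].

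### 1.4 Travelling waves and Airy functions

We collect some classical facts. For $q<1$, we normalise $U_q$ by $U_q(z)\sim e^{-z}$ at $+\infty$. The critical wave $U=U_1$ has a unique translate such that, for some $c_0>0$,
$$e^zU(z)=c_0z+O(z^2e^{-z})\quad\text{as }z\to+\infty.$$
We use this translate. The expansion can be differentiated.

Let $u_h$ solve $\partial_su_h=u_h''+2u_h'+u_h(1-u_h)$ with $u_h(0,z)=\mathbf 1_{\{z\le0\}}$. We use Bramson's tail estimates [6], see also [1, 5]. There is $C_B>0$ such that
$$s\,e^zu_h(s,z)\to C_B\,ye^{-y^2/4}\quad\text{as }s\to\infty,\ z/\sqrt s\to y>0,\tag{1.4}$$
$$e^zu_h(s,z)\le Cs^{-3/2}(z_++\log s)\,e^{-cz_+^2/s}\quad\text{for }s\ge2.\tag{1.5}$$

Set $A(Z)=\mathrm{Ai}(\alpha_1+Z)/\mathrm{Ai}'(\alpha_1)$. Then
$$A''=(Z+\alpha_1)A,\qquad A(Z)=Z+O(Z^3)\ \text{at }0,\qquad \int_0^\infty A^2=1,$$
and $\log A(Z)\sim-\frac23Z^{3/2}$ at $+\infty$.

Let $\mathbf p_S(Z,Z')$ be the heat kernel of $\partial_Z^2-Z$ on $(0,\infty)$ with Dirichlet condition. It is smooth up to the boundary and bounded by the Dirichlet heat kernel of $\partial_Z^2$. Its ground state is $A$. Hence, for $W\in L^2$ and locally uniformly in $Z$,
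$$e^{-\alpha_1S}\int_0^\infty\mathbf p_S(Z,Z')W(Z')\,dZ'\longrightarrow A(Z)\int_0^\infty WA\quad\text{as }S\to\infty.\tag{1.6}$$

Section 2 contains the diffusion estimates. Section 3 treats gliding arcs, and Section 4 the beginning of each arc. Section 5 gives examples, and the theorems are proved in Section 6.

## 2 Diffusion estimates

In Sections 2 to 4, $\gamma$ is regular, $\ell_n=O(n^{1/3})$ is a given sequence, and $u$ solves (1.1) with
$$u(0,\cdot)=\mathbf 1_{\{f\ge v^*+\ell_n/n\}}.$$

### 2.1 Localisation and the Feynman–Kac formula

Fix $\varepsilon>0$. Let $w\le u$ be the probability of reaching the target by a rescaled trajectory that stays in the *tube* $\{|x-\gamma_t|<\varepsilon\}$. It solves (1.1) in the tube and vanishes on its lateral boundary.

**Lemma 2.1.** *For each $t\in[0,1]$ there is $c>0$ such that $u-w\le\exp(-n(e_t+c))$ near $(t,\gamma_t)$.*

*Proof.* It suffices to consider starting points $(t_n,x_n)\to(t,\gamma_t)$. We let the process run slightly beyond its horizon, so that the difference between $t_n$ and $t$ plays no role. For a path $\omega$ with $\omega_t=\gamma_t$, put $K_s(\omega)=\int_s^t\kappa^*(\cdot,\omega,\dot\omega)$.

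Suppose $K_s(\omega)>e_t$ for some $s$. By the many-to-one formula and the Freidlin–Wentzell upper bound [14], $\omega$ has a neighbourhood that is followed down to time $s$ by at most $\exp(-n(e_t+c))$ particles on average. As $r$ is bounded, the same bound holds for the trajectories that are not close to a large compact level set of the action.

Take a finite cover. Outside an event of probability $\exp(-n(e_t+c))$, all trajectories lie in any prescribed neighbourhood of the compact set $\mathcal K=\{\omega:K_s(\omega)\le e_t\text{ for all }s\}$.

If $\omega\in\mathcal K$ and $f(\omega_0)\ge v^*$, its concatenation with $\gamma|_{[t,1]}$ is optimal. So $\omega=\gamma$ on $[0,t]$ by (R1). By compactness, a trajectory that is close enough to $\mathcal K$ and reaches the target stays in the tube. ∎

Whenever we compare $u$ with a function $\varphi$ near $(t,\gamma_t)$, the function $n^{-1}\log\varphi$ converges to $-e_t$ at that point. A bound on $u/\varphi$ near the point, or its limit there, can therefore be proved for $w/\varphi$ instead. In particular, we may decrease $\varepsilon$ at each step.

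For a smooth function $\varphi>0$, set
$$\mathcal R\varphi=\frac1\varphi\Big(-\partial_t+\frac{\Delta_a}{2n}+b\cdot\nabla+nr\Big)\varphi,\qquad\mathcal L^\varphi=-\partial_t+\frac{\Delta_a}{2n}+\Big(b+\frac{a\nabla\log\varphi}n\Big)\cdot\nabla.$$
Then $\mathcal Rw=nrw$ and
$$\mathcal L^\varphi(\tilde\varphi/\varphi)=(\mathcal R\tilde\varphi-\mathcal R\varphi)\,\tilde\varphi/\varphi.\tag{2.1}$$
The *$\varphi$-diffusion* $Y$ has space-time generator $\mathcal L^\varphi$. It runs towards decreasing $t$ and is always stopped when it leaves the tube. For $\rho=w/\varphi$ and a stopping time $\tau$,
$$\rho(t,x)=\mathbf E_{t,x}\Big[\rho(\tau,Y_\tau)\exp\int_\tau^t(\mathcal R\varphi-nrw)(s,Y_s)\,ds\Big].\tag{2.2}$$

### 2.2 Free arcs

A *correction* is a smooth function $\xi$, depending on $n$, which is $O(n^{1/3})$ together with each of its derivatives. Let $J$ solve the first equation of (1.2) and put $V=a\nabla J-b$. With $J$ we always use a correction such that
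$$\partial_t\xi+V\cdot\nabla\xi=-\tfrac12\Delta_aJ,\tag{2.3}$$
and we write $\zeta=nJ-\xi$. A direct computation gives $\mathcal Re^{-\zeta}=O(n^{-1/3})$. The $e^{-\zeta}$-diffusion satisfies
$$dY=\big(V+O(n^{-2/3})\big)dt+n^{-1/2}a^{1/2}dB.\tag{2.4}$$
Along a solution of (2.4), run in either direction of time,
$$d\zeta=\big(ng(t,Y,\nabla J)+O(n^{1/3})\big)dt+dN,\qquad d\langle N\rangle=\big(n|\nabla J|_a^2+O(n^{1/3})\big)|dt|,\tag{2.5}$$
where $N$ is a martingale.

**Lemma 2.2.** *Suppose $ue^\zeta\to1$ at $(t',\gamma_{t'})$, for some $t'$ interior to a free arc. Then the same holds at all later interior points, and $u\le Ce^{-\zeta}$ near the end of the arc. If this is the last arc, $x_n\to0$ and $\zeta(1,x_n)\to z$, then $u(1,x_n)\to U_q(z)$.*

*Proof.* Apply (2.2) to $\rho=we^\zeta$, stopping at time $t'$. It shows that $\rho$ is bounded, up to slightly beyond the end of the arc. The diffusion converges in probability to $\gamma$. On the open arc $J>0$, so $nw$ is exponentially small there. The first two claims follow.

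For the last one, parabolic estimates give subsequential limits $u_\infty(s,X)$ of $w(1+s/n,x_n+X/n)$ on $\{s\le0\}$. They solve the equation with frozen coefficients. In these variables $\zeta$ converges to an affine function $\zeta_\infty$.

As $g<0$ at the end of the arc, (2.5) shows that $\zeta$ grows linearly along the diffusion. Insert $w\le Ce^{-\zeta}$ in (2.2). We find that $u_\infty e^{\zeta_\infty}$ is at most 1 and tends uniformly to 1 as $\zeta_\infty\to\infty$.

The function $U_q(\zeta_\infty)$ solves the same equation. Thus $e^{\zeta_\infty}|u_\infty-U_q(\zeta_\infty)|$ is a bounded submartingale along the limiting diffusion. It tends to 0, so it vanishes. ∎

### 2.3 A Brownian motion above a parabola

Consider a junction $t_i\in(0,1)$. In the next lemma, $r$ and $\beta$ are evaluated at $(t_i,\gamma_{t_i})$, and $\delta=\beta/n$. The function $J$ is any solution of the first equation of (1.2). It may depend on $n$ if its derivatives are uniformly bounded.

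**Lemma 2.3.** *Let $x_n(\cdot)$ be a characteristic of $J$ on which $J=g=0$ at a time $t_n\to t_i$, with position and momentum converging to $(\gamma_{t_i},p_{t_i})$. Put $S=n^{1/3}r\beta^{2/3}(t-t_n)$. Let $Y$ solve (2.4), in either direction, for a small fixed duration. Suppose it starts at $S=S_0+o(1)$, within $O(n^{-2/3})$ of the characteristic.*

*Then the increments of $\delta^{1/3}\zeta-S^2$, indexed by $|S-S_0|$, converge in law to those of $\sqrt2B$. Moreover,*
$$\lim_{T\to\infty}\limsup_{n\to\infty}\mathbf P\big(\delta^{1/3}\zeta\le1\text{ at some time with }|S|\ge T\big)=0.$$

*Proof.* By Gronwall's inequality, $|Y_t-x_n(t)|\le C(n^{-2/3}+n^{-1/2}N_t^*)$, where $N^*$ is the running supremum of $|\int a^{1/2}dB|$. For bounded $S$ we thus have $g=2r\mu(t-t_n)+o(n^{-1/3})$ and $|\nabla J|_a^2\to2r$. The first claim follows from (2.5).

On the characteristic, $J\ge c(t-t_n)^2$. Hence $\delta^{1/3}\zeta\ge cS^2-C-Cn^{1/6}N^*$. Doob's inequality on dyadic ranges of $|S|$ gives the second claim. ∎

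## 3 Estimates along a gliding arc

Fix a gliding arc $[t_i,t_{i+1}]$. A function is *tangential* if it is constant along the normal geodesics to each $\Gamma_t$. Its gradient is then $a$-orthogonal to $\nabla\psi$. We extend functions on $\Gamma$, such as $\beta$, tangentially, and write $\bar r$ for the extension of $r|_\Gamma$. A dot denotes the derivative along gliding rays.

We use a tangential correction that solves, on $\Gamma$,
$$\dot\xi=-\mu\xi+\alpha_1n^{1/3}r\beta^{2/3}+\frac12\Big(\frac{\dot\beta}\beta-\mu-\Delta_a\psi\Big).\tag{3.1}$$
Set
$$\delta=\beta/n,\qquad z=n\psi-\xi,\qquad Z=\delta^{1/3}z.$$
In the tube, $|Z|\le C\varepsilon n^{2/3}$ and $|\psi|\le Cn^{-2/3}(1+|Z|)$.

On a gliding ray that starts at time $t_*$, let $S=n^{1/3}r\beta^{2/3}(t-t_*)$, with $r$ and $\beta$ taken at its starting point. We extend $S$ tangentially. Finally, put
$$k_1=\frac{\dot\beta}{3n\bar r\beta},\qquad k=\delta-k_1,\qquad\lambda=\alpha_1\delta^{2/3}-\frac k2+k_1.$$
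Then (3.1) reads $\dot\xi=-\mu\xi-\frac12\Delta_a\psi+nr\lambda$.

### 3.1 An approximate solution

**Lemma 3.1.** *Let $\varphi=e^{-z}h$, where $h$ depends on $z$ and on the projection on $\Gamma$. Suppose that $\partial_z\log h$ and its first derivatives are bounded. Suppose also that the tangential derivatives of $\log h$ of orders 1 and 2, at fixed $z$, are $O(1+|Z|^{3/2})$. Then*
$$\frac{\mathcal R\varphi}{nr}=\frac{h''}h+(\delta z+\lambda)\Big(\frac{h'}h-1\Big)-\frac{\dot h}{n\bar rh}+O\big(n^{-4/3}(1+Z^2)\big).\tag{3.2}$$

*Proof.* With $D=\partial_t-b\cdot\nabla$,
$$\mathcal R\varphi=-D\log\varphi+\frac1{2n}\big(\Delta_a\log\varphi+|\nabla\log\varphi|_a^2\big)+nr.$$
On tangential functions, $D$ equals the dot derivative on $\Gamma$. The difference is therefore $O(|\psi|)$ times their first derivatives. By (1.2), $D\psi=-2r-\mu\psi$. Hence
$$\frac{|\nabla z|_a^2}{2rn^2}=1+O(n^{-4/3}),\qquad\frac1{nr}\Big(-Dz+\frac{\Delta_az}{2n}\Big)=2+\delta z+\lambda+O(\psi^2+n^{-4/3}).$$
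The chain rule gives the main terms of (3.2). By orthogonality, the remaining terms are bounded by
$$C\big(\psi^2+n^{-4/3}+n^{-1}|\psi|(1+|Z|^{3/2})+n^{-2}|Z|^3\big).$$
This is $O(n^{-4/3}(1+Z^2))$ in the tube. ∎

Let $\chi$ be smooth, with $\chi=0$ on $(-\infty,-1]$ and $\chi=1$ on $[0,\infty)$. Our approximate solution is
$$\varphi_0=U(z)e^{\chi(z)P},\qquad P=\log\frac{A(Z)}Z-\frac{kz^2}4-\frac{\lambda z}2.$$

**Lemma 3.2.** *With $R=Cn^{-1/3}(1+Z^2)$, we have $|\mathcal R\varphi_0-nr\varphi_0|\le n^{1/2}r\varphi_0+R$.*

*Proof.* Lemma 3.1 applies. The function $h_*=e^zU$ satisfies $h_*''=Uh_*$.

For $z\le1$, the function $\chi P$ and its derivatives are $O(n^{-2/3})$. Moreover $zU'/U$ is bounded and $\varphi_0\ge c$. The claim follows from (3.2).

For $z\ge1$, consider first
$$h_0=ze^P=\delta^{-1/3}A(Z)e^{-kz^2/4-\lambda z/2}.$$
Put $Q=\delta^{1/3}A'(Z)/A(Z)$. Up to errors $O(n^{-4/3}(1+Z^2))$,
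$$\frac{h_0''}{h_0}=\alpha_1\delta^{2/3}+\delta z-(kz+\lambda)Q-\frac k2,$$
$$(\delta z+\lambda)\Big(\frac{h_0'}{h_0}-1\Big)=(\delta z+\lambda)(Q-1),\qquad\frac{\dot h_0}{n\bar rh_0}=k_1(zQ-1).$$
In (3.2), the terms containing $Q$ cancel by the choice of $k$, and the others by the choice of $\lambda$.

Since $h_*'/h_*=1/z+O(U)$, replacing $h_0$ by $h=h_*e^P$ adds
$$U+O\big(U(|P'|+\delta z+|\lambda|)\big).$$
For $z\le L$, this differs from $\varphi_0=Ue^P$ by $O(n^{-2/3}L^2\varphi_0)$. For $z\ge L$, both quantities are $O(n^{-2})$. ∎

### 3.2 Lyapunov functions

Fix a smooth $F>0$ that is constant on $(-\infty,-1]$, equals $e^{-Z}$ on $[1,\infty)$, and satisfies $F''\le-4F$ near 0. For a constant $C_1\ge0$, set
$$\varphi_1=n^{1/3}F(Z)\,e^{-z+C_1z^2/n},\qquad\Lambda=\varphi_1/\varphi_0,\qquad\mathcal L=\mathcal L^{\varphi_0}.$$

**Lemma 3.3.** *For $\varepsilon$ small, $\Lambda\ge ce^{|Z|}$. There are a compact interval $I\subset(0,\infty)$ and constants $c_1,C_2>0$ such that*
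$$(\mathcal L+R)(e^{-c_1S}\Lambda)\le0\quad\text{where }Z\notin I,\tag{3.3}$$
*and such that $(\mathcal L+R)G\le0$ and $(\mathcal L+R)G_T\le0$ for every $T$, where*
$$G=(1+n^{-1/2}\Lambda)\,e^{C_2n^{-1/6}t},\qquad G_T=e^{-c_1(S-T)}(\Lambda-C_2)+2C_2G.$$

*Proof.* The lower bound is clear for $z\le0$. For $z\ge0$ it follows from the decay of $A$ and from $z^2/n\le C\sqrt\varepsilon\,Z^{3/2}$.

Lemma 3.1 gives
$$\mathcal R\varphi_1=nr\delta^{2/3}\big(F''/F-Z-\alpha_1+O(\varepsilon)(1+|Z|)\big),$$
and we have $R=O(\varepsilon)n^{1/3}(1+|Z|)$. By (2.1) and Lemma 3.2,
$$(\mathcal L+R)\Lambda\le\big(\mathcal R\varphi_1-\tfrac12nr\varphi_0+2R\big)\Lambda.$$
The bracket is at most $-cn^{1/3}$ in three regions: for large $Z$, for $Z$ near 0 by the choice of $F$, and for $z\le0$ because $\varphi_0\ge c$ there. On the remaining interval $I$, the function $\Lambda$ is bounded. Thus
$$(\mathcal L+R)\Lambda\le n^{1/3}\big(C\mathbf 1_I(Z)-c\Lambda\big).\tag{3.4}$$
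As $R\le Cn^{-1/3}\Lambda$, this proves the claim on $G$ for large $C_2$.

The function $S$ is tangential, with $DS\asymp n^{1/3}$ and derivatives $O(n^{1/3})$. The tangential part of $\nabla\log\varphi_j$ is $O(\varepsilon n)$. So, for $j=0,1$ and fixed $c_1\le1$,
$$\mathcal R(e^{-c_1S}\varphi_j)-\mathcal R\varphi_j\asymp c_1n^{1/3}.$$
For small $c_1$, (2.1) and (3.4) now give
$$(\mathcal L+R)(e^{-c_1S}\Lambda)\le Cn^{1/3}e^{-c_1S}\mathbf 1_I(Z),\qquad\mathcal Le^{-c_1S}\ge cn^{1/3}e^{-c_1S}.$$
This proves (3.3), and the claim on $G_T$ for large $C_2$. ∎

### 3.3 Convergence of the ratio

**Proposition 3.4.** *Assume that, on the surface $\{S=2\}$:*

*(a) $u\le C\varphi_1$ near $(t_i,\gamma_{t_i})$, for some $C_1$;*

*(b) $\delta^{1/3}e^zu\to W_0(Z)$ along all sequences that tend to $(t_i,\gamma_{t_i})$ with $Z$ converging in $(0,\infty)$, and $\int_0^\infty W_0A=c_0$.*

*Let $t\in(t_i,t_{i+1}]$. Then $u\le C\varphi_1$ near $(t,\gamma_t)$. Moreover, $u/\varphi_0\to1$ along all sequences that tend to $(t,\gamma_t)$ with $-z$ and $Z$ bounded above.*

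*Proof.* **Upper bound.** Let $\rho=w/\varphi_0$ and $H=(|\rho-1|-n^{-1/2})_+$. We have
$$\mathcal L\rho=(nr\varphi_0\rho-\mathcal R\varphi_0)\rho.$$
By Lemma 3.2, this is at least $-R\rho$ where $\rho>1+n^{-1/2}$, and at most $R\rho$ where $\rho<1-n^{-1/2}$.

Let $\mathcal E\ge1$ be the exponential of the integral of $R$ along the $\varphi_0$-diffusion. As $\rho\le H+2$, the Itô–Tanaka formula shows that
$$(H+2)\,\mathcal E\ \text{ is a submartingale.}\tag{3.5}$$
By Lemma 3.3, $G\mathcal E$ and $G_T\mathcal E$ are supermartingales. Note that $G_T\ge C_2$ on $\{S\ge T\}$ and $G_T\ge\Lambda$ on $\{S=T\}$.

By (a), $H+2\le CG_2$ on $\{S=2\}$. The same holds on the lateral boundary, where $\rho=0$. It therefore holds on $\{S\ge2\}$. In particular $H+2\le C\Lambda$, and $w\le C\varphi_1$.

**Relaxation to the ground state.** Start from points tending to $(t_i,\gamma_{t_i})$, with $(S,Z)$ converging in $(2,\infty)\times(0,\infty)$. Apply (2.2) with $\varphi=\delta^{-1/3}e^{-z}$, stopping when $S=2$, $z=L$ or $Z=K$.

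Along this diffusion, $S$ is asymptotically deterministic and $Z$ converges to a Brownian motion with variance 2 per unit of $S$. By (3.2), $\mathcal R\varphi=-nr\delta^{2/3}(Z+\alpha_1+o(1))$. The term $nrw$ is negligible, since $w\le C\varphi_1$ and $z\ge L$.

The exit at $Z=K$ contributes $O(e^{-K})$. The exit at $z=L$ contributes $o(1)$. Indeed, the diffusion then reaches $z=0$ at once with high probability, and $w/\varphi\le\delta^{1/3}$ there. Letting $K\to\infty$, we obtain
$$\delta^{1/3}e^zw\to e^{-\alpha_1(S-2)}\int_0^\infty\mathbf p_{S-2}(Z,Z')W_0(Z')\,dZ'.$$
Also $\delta^{1/3}e^z\varphi_0\to c_0A(Z)$. By (1.6) and (b), $\limsup H\le\eta_T$ along all such sequences with $Z\in I$ and $T\le S\le3T$, where $\eta_T\to0$ as $T\to\infty$.

**Propagation.** Start the $\varphi_0$-diffusion from a sequence as in the statement. There $\Lambda=O(n^{1/3})$, so $G\to1$ and $G_T\to2C_2$.

The supermartingale $G\mathcal E$ shows that $\mathcal E\to1$ in $L^1$ at any stopping time. It also shows that $\sup|Z|=O(\log n)$ with high probability. The label of the gliding ray, extended tangentially, then has drift $o(1)$ and bracket $O(1/n)$. So the diffusion converges in probability to $\gamma$.

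Run it until $S=2T$, and then until $Z\in I$ or $S=T$. Call this time $\tau$. By (3.5), the initial value of $H$ is at most $\mathbf E[(H\mathcal E)_\tau]+o(1)$. There are three contributions.

- A lateral exit has probability $o(1)$, and $H\le1$ there.
- If $Z\in I$ at time $\tau$, then $H$ is bounded. The martingale part of $S$ is $o(1)$, so $S\le3T$ with high probability. This case contributes at most $\eta_T+o(1)$.
- If $S=T$ at time $\tau$, use $H\le C\Lambda$ and (3.3). The contribution is at most $Ce^{-c_1T}$ times the mean of $\Lambda\mathcal E$ on reaching $S=2T$. That mean is at most $2C_2+o(1)$, by the supermartingale $G_{2T}\mathcal E$.

Letting $n\to\infty$ and then $T\to\infty$ gives $H\to0$. ∎

## 4 The beginning of an arc

Near $\gamma_0$, let $\psi(0,\cdot)$ be the signed distance to $\Gamma_0$ as before, whatever the kind of the first arc. Write $p_0=\sigma\nabla\psi(0,\gamma_0)$. Then $\sigma=1$ if the first arc is gliding, and $\sigma>1$ if it is free.

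By the implicit function theorem, the target is locally $\{n\psi\le\xi_0\}$, for a tangential correction $\xi_0$ such that
$$\sigma\xi_0(\gamma_0)=-\theta_0\ell_n+o(1).\tag{4.1}$$

If $\xi$ solves (3.1) with initial value $\xi^{\rm in}$ on a gliding ray, then for bounded $S$,
$$\xi=\xi^{\rm in}+S\big(\alpha_1-\delta^{1/3}\xi^{\rm in}\big)+O(n^{-1/3}).\tag{4.2}$$

### 4.1 A gliding first arc

**Lemma 4.1.** *If the first arc is gliding, the assumptions of Proposition 3.4 hold with*
$$\xi^{\rm in}=\xi_0-\log n+\log\big(2\sqrt\pi\,C_B\,\beta(0,\gamma_0)/c_0\big).$$

*Proof.* Extend $\xi_0$ as a constant along the rays. Put $z_0=n\psi-\xi_0$, $\varphi=e^{-z_0}$ and $\rho=w/\varphi$. We only consider times $t=O(n^{-1/3})$. By (1.2),
$$\mathcal R\varphi=-n\mu\psi+O(1+n^{1/3}|\psi|),\qquad\mathcal L^\varphi z_0=O(1+n|\psi|).\tag{4.3}$$
The bracket of $z_0$ grows at rate $2nr+O(1)$.

We always have $\rho\le e^{z_0}$, and the weight in (2.2) is bounded as long as $z_0\ge-L$. Stopping at $z_0=0$ and using the exponential martingale inequality, we get
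$$\rho\le C\exp\big(-c(z_0)_+^2/(nt)\big).\tag{4.4}$$

**Times up to $t'=n^{-9/10}$.** Take $x_*\in\Gamma_0$ near $\gamma_0$, and put $s=nr(0,x_*)t$. Fix $\eta>0$. We claim that at time $t'$, within distance $O(n^{-2/3}L)$ of $x_*$,
$$e^{z_0}u_h(s,z_0+\eta)-n^{-1/2}\le\rho\le e^{z_0}u_h(s,z_0-\eta)+n^{-1/2}.\tag{4.5}$$

Let $u_\eta$ solve the equation of $u_h$, with a smooth initial datum between $\mathbf 1_{\{z\le0\}}$ and $\mathbf 1_{\{z\le\eta\}}$. The function $\rho_\eta=e^zu_\eta$ solves $\partial_s\rho_\eta=\rho_\eta''-u_\eta\rho_\eta$. It is bounded together with its first two derivatives in $z$.

By (4.3), $\rho_\eta(s,z_0)$ satisfies the equation of $\rho$ in this region, up to an error $O(n^{1/3}L)$. In the equation for $\rho-\rho_\eta$, the nonlinearity gives the nonnegative killing rate $nr(w+u_\eta)$. During the time $t'$, the diffusion moves by more than $n^{-2/3}$ with probability $O(n^{-10})$. Hence
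$$\rho-\rho_\eta\le Cn^{1/3}Lt'\le n^{-1/2}.$$
As $u_\eta(s,z)\le u_h(s,z-\eta)$, this is the upper bound in (4.5). The lower bound is symmetric.

**Times up to $S=2$.** Start on $\{S=2\}$, with $z_0\ge-L$ and $\delta^{1/3}z_0\le\log n$. Outside an event of probability $O(n^{-10})$, the diffusion stays within $O(n^{-2/3}L)$ of a gliding ray. The total drift of $z_0$ is then $O(L)$, and its bracket is within $O(L)$ of the deterministic clock $2n\int r$ of that ray.

By the Dambis–Dubins–Schwarz theorem, $z_0$ stays within $CL$ of a Brownian motion run with this clock, again up to probability $O(n^{-10})$. The weight in (2.2), without the term $nrw$, is
$$\exp\Big(-2\delta^{1/3}\xi_0-\int\delta^{1/3}z_0\,dS+o(1)\Big).$$

Paths stopped at $z_0=-L$ contribute $O(e^{-L})$. On paths that stay above $L$, the term $nrw$ is negligible by (4.4). Thus $\rho$ lies, up to a factor $1+o(1)$ and an error $O(n^{-10})$, between two Brownian expectations. They have barriers at $\pm CL$, and their terminal functions are the bounds on $\rho(t',\cdot)$, displaced by at most $CL$.

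As $Z'\to0$ and $S\to2$, we have
$$\mathbf p_S(Z,Z')/Z'\to\partial_2\mathbf p_2(Z,0),\qquad\mathbf p_S(Z,Z')\le CZ'e^{-cZ^2}.$$
So only the first moments of the terminal functions matter. By (1.4) they converge to
$$e^{\pm\eta}C_B\int_0^\infty y^2e^{-y^2/4}dy=2\sqrt\pi\,C_Be^{\pm\eta}.$$
For domination, use (4.5) and (1.5) when $z_0\le L\sqrt s$, and (4.4) beyond. Here $s\asymp n^{1/10}$, so the displacements $CL$ and the error $n^{-1/2}$ are negligible.

We obtain $\rho\le Cn^{-2/3}e^{-Z}$. By (4.4), this also holds when $\delta^{1/3}z_0\ge\log n$. Letting $\eta\to0$, we also obtain, when $Z$ has a positive limit,
$$\delta^{-2/3}e^{2\delta^{1/3}\xi_0}\rho\to2\sqrt\pi\,C_B\,\partial_2\mathbf p_2(Z,0).$$
By (4.2), these two statements give (a), which is trivial for $z\le0$, and (b) with $W_0=c_0e^{-2\alpha_1}\partial_2\mathbf p_2(\cdot,0)$. Differentiating $\int A(Z)\mathbf p_2(Z,Z')dZ=e^{2\alpha_1}A(Z')$ at $Z'=0$ shows that $\int W_0A=c_0$. ∎

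### 4.2 From a free arc to a gliding arc

**Lemma 4.2.** *Suppose that the assumption of Lemma 2.2 holds, with correction $\xi^f$, on a free arc followed by a gliding arc. There is a constant $j$, independent of $(\ell_n)$, such that the assumptions of Proposition 3.4 hold with*
$$\xi^{\rm in}=\xi^f-\tfrac13\log n+j\quad\text{on }\{J=g=0\}.$$

*Proof.* Use as coordinates $\psi$, the label of the gliding ray, and the time $\tau=t-t_*$ since its start. The function $\Phi=J-\psi$ and its differential vanish on $\{\tau=\psi=0\}$. By (1.2),
$$\big(\partial_t+(a\nabla\psi-b)\cdot\nabla\big)\Phi+\tfrac12|\nabla\Phi|_a^2=\mu\psi.$$
The vector field on the left is $\partial_\tau+O(\psi)$. The terms of first order give $\Phi=\mu\tau\psi+O(\psi^2+|\tau|^3)$. On $\{\psi=0\}$ we deduce $\partial_\tau\Phi=-r\mu^2\tau^2+O(|\tau|^3)$. Hence
$$\Phi=\mu\tau\psi-\tfrac13r\mu^2\tau^3+O(\psi^2+\tau^2|\psi|+\tau^4),$$
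with $r$ and $\mu$ evaluated at the start of the ray.

The point considered is within $O(|\psi|+\tau^2)$ of the free ray with the same start. Along that ray, $\xi^f$ varies by $O(|\tau|)$. With (4.2), we get on $\{S=2\}$
$$z-\zeta=\tfrac13\log n-j+\tfrac83-2(Z+\alpha_1)+O\big(n^{-1/3}(1+Z^2)\big).\tag{4.6}$$
Since $u\le\min(1,Ce^{-\zeta})$, this proves (a) for $C_1$ large.

Now let $Z$ have a positive limit. Apply (2.2) to $\rho=we^\zeta$, stopping at $\zeta=-L$ or at a fixed time slightly before the junction. Paths that reach $-L$ contribute $O(e^{-L})$, because $w\le1$. On paths that stay above $L$, the term $nrw$ is negligible, and the terminal value tends to 1 in probability by Lemma 2.2. By Lemma 2.3,
$$\rho\to\mathbf P\big(Z+\sqrt2B_s+s^2-4s>0\text{ for all }s\ge0\big)>0.$$
With (4.6), this gives (b), with $W_0$ equal to $e^{-j}$ times a fixed positive integrable function. We choose $j$ so that $\int W_0A=c_0$. ∎

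### 4.3 The beginning of a free arc

Let $[t_i,t_{i+1}]$ be a free arc. If $i\ge1$, assume that Proposition 3.4 applies to the previous arc, and call its correction $\xi^g$. If $i=0$, put $\xi^g=\xi_0$.

For $t'>t_i$ and $x$ near $\gamma_{t'}$, let $P(x)$ be the space-time starting point of the ray that reaches $(t',x)$. Let $\sigma(x)\nabla\psi$ be its initial momentum, so that $\sigma(x)=1$ if $i\ge1$.

**Lemma 4.3.** *For $t'-t_i$ small, there is a constant $j$, independent of $(\ell_n)$, such that $ue^\zeta\to1$ at $(t',\gamma_{t'})$ for the correction*
$$\xi(t',x)=\sigma(x)\,\xi^g(P(x))+\nu_i\log n+j.$$

*Proof.* The function $J$ is singular at the beginning of the arc, so we use a smooth auxiliary phase.

Let $x_n\to\gamma_{t'}$. Let $x_n(\cdot)$ be the corresponding ray, $t_n$ its starting time and $\sigma_n=\sigma(x_n)$. Let $\tilde J$ and $\tilde\xi$ solve the first equation of (1.2) and (2.3), with
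$$\tilde J=\sigma_n\psi-2C_1\psi^2,\qquad\tilde\xi=\sigma_n\xi^g\qquad\text{at time }t_n,$$
where $C_1=0$ if $i=0$. If $t'-t_i$ is small, $\tilde J$ exists in the tube up to time $t'$ and converges smoothly as $n\to\infty$. The ray $x_n(\cdot)$ is one of its characteristics, so $\tilde J(t',x_n)=J(t',x_n)$.

Put $\tilde\zeta=n\tilde J-\tilde\xi$ and $\rho=we^{\tilde\zeta}$. Let $N=1$ if $i=0$, and $N=n^{1/3}$ otherwise. With $z=n\psi-\xi^g$, we have
$$\rho(t_n,\cdot)\le CNe^{-c|z|/N},\tag{4.7}$$
by Proposition 3.4 if $i\ge1$, and directly if $i=0$. By (2.2), $\rho\le CN$ at later times. Since $n^{\nu_i}=N^2/\sqrt n$, it suffices to show that $\sqrt n\,N^{-2}\rho(t',x_n)$ has a positive limit, independent of $(x_n)$ and $(\ell_n)$.

Write the equation of $\rho$ in Fokker–Planck form. It shows that $\rho(t,\cdot)$ is the density of a diffusion $Y$ of type (2.4), with $V=a\nabla\tilde J-b$. This diffusion runs towards *increasing* $t$, starts from the measure $\rho(t_n,x)dx$, and is killed outside the tube. It carries the weight
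$$\Pi\,\exp\Big(\int\operatorname{div}V+o(1)\Big),\qquad\Pi=\exp\Big(-n\int rw\Big).$$
We identify the limit of $\Pi$, for starting points that tend to $\gamma_{t_i}$ with $z/N$ converging.

*Case $i\ge1$.* We may also kill $Y$ when $\tilde\zeta\le-L$. As $\rho\le e^{-L}$ there, the maximum principle shows that this changes $\rho$ by $O(e^{-L})$. Above $L$, the term $nrw$ is negligible. By Lemma 2.3, $\Pi$ then converges to the indicator of
$$\{Z+\sqrt2B_s+s^2>0\text{ for all }s\ge0\}.$$
Moreover $\delta^{1/3}\rho(t_n,\cdot)\to c_0A(Z)\mathbf 1_{\{Z>0\}}$ for $Z\neq0$, by Proposition 3.4 and the bound $w\le1$.

*Case $i=0$.* On the scale $1/n$, the function $w$ converges to the solution with frozen coefficients and half-space initial datum, and $Y$ converges to a Brownian motion with drift. We have $w\le Ce^{-\tilde\zeta}$, and $\tilde\zeta$ grows linearly by (2.5), since $g>0$. So $\Pi$ converges in law to a positive variable whose law depends only on $z$. A similar constant appears in [9]. Moreover $\rho(t_n,\cdot)\to e^{\sigma z}\mathbf 1_{\{z\le0\}}$.

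In both cases, up to an arbitrarily small error, $\Pi$ is determined by the path during a time $o(1)$. It is therefore asymptotically independent of the later motion of $X_t=\sqrt n\,(Y_t-x_n(t))$. The process $X$ converges to the Gaussian diffusion $dX=\nabla V\,X\,dt+a^{1/2}dB$.

In the variable $X$, the initial measure multiplied by $\sqrt n\,N^{-2}$ concentrates on the hyperplane $p_{t_i}^\perp$. By Gronwall's inequality, the probability that $X_t$ lies in a fixed bounded set is at most $Ce^{-c|X_{t_n}|^2}$. With (4.7), dominated convergence applies. For $t>t_i$, the function $\sqrt n\,N^{-2}\rho(t,\cdot)$ converges vaguely, in the variable $X$, to a positive multiple of the Gaussian kernel integrated over $p_{t_i}^\perp$. This limit does not depend on $(x_n)$ or $(\ell_n)$.

Near time $t'$, the term $nrw$ is exponentially small. In the variables $(t,X)$, our functions are then nonnegative solutions of uniformly parabolic equations with locally bounded coefficients, and they are locally bounded in $L^1$. Interior estimates make them equicontinuous. So the convergence holds pointwise, in particular at $(t',0)$. ∎

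## 5 Identification of regular paths

This section is not used in the proofs of the theorems. We first give a class of environments, in any dimension, for which only (R2) has to be checked.

**Proposition 5.1.** *Suppose that $a$ and $b$ do not depend on $x$, and that $f$ and all the $r(t,\cdot)$ are concave on an open ball containing the admissible paths. Then any admissible path that satisfies (R2) is optimal and regular.*

*Proof.* As $1/\theta$ is nondecreasing, an integration by parts gives $\int_0^1\kappa^*/\theta\le0$ along every admissible path, with equality along $\gamma$. The functional
$$\omega\mapsto f(\omega_0)-\int_0^1\kappa^*(t,\omega_t,\dot\omega_t)\,\frac{dt}{\theta_t}$$
is strictly concave on paths in the ball with $\omega_1=0$. Condition (R2) says that $\gamma$ is a critical point. This proves optimality and (R1).

Let $(x',p')$ be the variation of the rays produced by a nonzero variation of the parameters of an arc. By construction, it is preceded by variations on the earlier arcs. On gliding arcs and at junctions we have $p\cdot x'=0$. At a junction, $x'$ is continuous and $p'$ jumps by a multiple of $p$. Hence $Q=p'\cdot x'/\theta$ is continuous, and
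$$Q_0=-x'\cdot\nabla^2f\,x'\ge0,\qquad\theta\dot Q=|p'|_a^2-x'\cdot\nabla^2r\,x'\ge|p'|_a^2.$$
If $x'_t=0$ for some $t>t_i$, then $p'=0$ on $[t_i,t]$, and so $x'=0$ there. This is impossible, because by induction the variation $(x',p')$ is nonzero at $t_i$. At the start of a gliding arc, induction also gives $x'\ne0$. This proves (R3). ∎

**Example 5.2.** Take $d=1$, $a=1$, $b=0$, $f(x)=x$, and $r=r(x)$ with $r'>0$. Parametrise paths by elapsed time, and let $K_s=\int_0^s(\dot\omega^2/2-r(\omega))$. Admissibility means $K\le0$.

The running maximum of an admissible path is admissible. For a nondecreasing admissible path,
$$\int_0^{\omega_1}\frac{dx}{\sqrt{2r(x)}}-1\le\int_0^1\frac{dK_s}{2r(\omega_s)}\le0,$$
with equality throughout exactly when $\dot\omega=\sqrt{2r(\omega)}$. This path is therefore the only optimal one. It is a gliding ray with $\mu=2r'/\sqrt{2r}>0$, so it is regular. We obtain
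$$\int_0^{v^*}\frac{dx}{\sqrt{2r(x)}}=1,\qquad l^*=\frac{\alpha_1\sqrt{r(v^*)}}{2^{2/3}}\int_0^{v^*}\frac{r'(x)^{2/3}}{r(x)^{3/2}}\,dx,\qquad c^*=-\frac1{\sqrt{2r(v^*)}}.$$

## 6 The maximal displacement

*Proof of Theorems 1.2 and 1.3.* We argue by induction on the arcs. A gliding arc is started by Lemma 4.1 or 4.2 and crossed by Proposition 3.4. A free arc is started by Lemma 4.3 and crossed by Lemma 2.2.

It remains to follow $\Xi_t=\xi(t,\gamma_t)$. On a gliding arc $\dot\theta=-\mu\theta$, so (3.1) gives
$$\frac d{dt}\frac{\Xi_t}{\theta_t}=\frac{\alpha_1(r\mu^2)^{1/3}}{\theta_t}\,n^{1/3}+\frac1{2\theta_t}\Big(\frac{\dot\beta}\beta-\mu-\Delta_a\psi\Big).$$
On a free arc $\theta$ is constant, and (2.3) changes $\Xi$ by a constant. At the beginning of each arc, $\Xi$ increases by $\nu_i\log n$ plus a constant. None of these constants depends on $n$ or on $(\ell_n)$. With (4.1), we obtain a constant $y^*$ such that
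$$\Xi_1=\theta_1\big(l^*n^{1/3}+c^*\log n+y^*-\ell_n\big)+o(1).\tag{6.1}$$
For a single gliding arc, Lemma 4.1 gives the value (1.3).

Let $x_n=O(n^{-2/3})$. At $(1,x_n)$, the variable $z$ or $\zeta$ of the last arc equals $np_1\cdot x_n-\Xi_1+o(1)$. If this converges to a real number $z_\infty$, then $u(1,x_n)\to U_q(z_\infty)$, by Proposition 3.4 or Lemma 2.2.

Taking $\ell_n=0$ proves Theorem 1.3. For Theorem 1.2, take $x_n=0$ and $\ell_n=l^*n^{1/3}+c^*\log n+y$. Then $u(1,0)=\mathbf P(M_n\ge nv^*+\ell_n)$, and (6.1) gives $z_\infty=\theta_1(y-y^*)$. ∎
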